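\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\GT{\mathbb{GT}}
\newcommand\E{\mathbb E}
\newcommand\cA{\mathcal A}
\newcommand\cI{\mathcal I}
\newcommand\mm{\mathfrak m}
\newcommand\rr{\mathfrak r}
\newcommand\ep{\varepsilon}
\newcommand\la{\lambda}
\newcommand\om{\omega}
\newcommand\sa{\mathsf a}
\newcommand\sbb{\mathsf b}
\DeclareMathOperator\sgn{sgn}

\begin{document}
\title[Strong solutions for boundary processes]{Strong solutions for the boundary processes of the infinite-dimensional classical groups, and their Pickrell limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
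We prove that the Borodin--Olshanski process on the boundary of the Gelfand--Tsetlin graph is the pathwise unique strong solution of an explicit infinite system of stochastic differential equations with logarithmic interaction. This holds for every starting point and every Jack parameter. The process is strong Feller and converges to equilibrium in total variation. We also show that Cuenca's processes for the orthogonal and symplectic groups belong to the same family after a quadratic change of variables, and that they converge on path space to the boundary Pickrell process. This answers a question of Bufetov and Kawamoto.
\end{abstract}

\section{Introduction}

\subsection{The method of intertwiners}
Our purpose is to identify the boundary processes attached to the infinite-dimensional classical groups as unique strong solutions of stochastic differential equations, and to obtain the boundary Pickrell process from them.

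Borodin and Olshanski \cite{BO12} observed that Markov semigroups commuting with the links of a projective system determine a Markov semigroup on its boundary. In this way they constructed a process on the space of extreme characters of $U(\infty)$ which preserves the $zw$-measure of \cite{Ols03,BO05}. Cuenca \cite{Cue18} treated the orthogonal and symplectic groups. Assiotis \cite{Ass20} and Bufetov and Kawamoto \cite{BK} treated projective systems of random matrix spectra.

The construction does not say how the coordinates of a boundary point move. For $U(\infty)$, the continuity of the paths was left open in \cite{BO12}, and the generator was computed in \cite{Ols16} as a formal differential operator in the Laurent coefficients of the character. At the end of \cite{BK} it is asked how Cuenca's processes are related to the boundary Pickrell process, and whether the relation is a diffusive scaling limit.

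We work with an arbitrary Jack parameter $\theta>0$. The values $\theta=1,\frac12,2$ correspond to $U(\infty)$, $U(\infty)/O(\infty)$ and $U(2\infty)/Sp(\infty)$. Let $\GT_N$ be the set of signatures $\la=(\la_1\ge\dots\ge\la_N)\in\Z^N$, and let $J_\la(u_1,\dots,u_N)$ be the Jack Laurent polynomial normalised by $J_\la(1^N)=1$. Let $\Omega$ be the set of $\om=(\alpha^\pm,\beta^\pm,\delta^\pm)$, where $\alpha^\pm,\beta^\pm$ are non-increasing non-negative sequences and
\[
\beta_1^++\beta_1^-\le1,\qquad \gamma^\pm:=\delta^\pm-\sum_i(\theta\alpha_i^\pm+\beta_i^\pm)\ge0 .
\]
It is locally compact in the product topology. Put
\[
\Phi(u;\om)=e^{\gamma^+(u-1)+\gamma^-(u^{-1}-1)}\prod_i\frac{(1+\beta_i^+(u-1))(1+\beta_i^-(u^{-1}-1))}{(1-\alpha_i^+(u-1))^\theta(1-\alpha_i^-(u^{-1}-1))^\theta}.
\]
Markov kernels $\Lambda_N^{N+1}$ and $\Lambda_N^\Omega$ are defined, for $u$ in the torus $\T^N$, by
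\begin{equation}\label{links}
J_\la(u,1)=\sum_\mu\Lambda_N^{N+1}(\la,\mu)J_\mu(u),\qquad
F_u(\om):=\prod_{i=1}^N\Phi(u_i;\om)=\sum_\mu\Lambda_N^\Omega(\om,\mu)J_\mu(u).
\end{equation}

Let $p(x)=(x-z)(x-z')$ and $q(x)=(x+w)(x+w')$ have real coefficients. We assume throughout that
\[
\Sigma:=z+z'+w+w'>-1,\qquad \inf_{\Z+\theta\Z}p>0,
\]
and that we are in one of two cases. In the \emph{two-sided case}, $\inf_{\Z+\theta\Z}q>0$; for $\theta=1$ these are the parameters of \cite{BO12}. In the \emph{one-sided case}, $w=0$ and $w'>-1$. We then restrict $\GT_N$ to $\la_N\ge0$ and $\Omega$ to $\delta^-=0$, and omit $\alpha^-$ and $\beta^-$.

Set $\ell_i=\la_i-\theta(i-1)$ and $\bar\ell_i=\la_i+\theta(N-i)$. Let $Q_N$ be the generator of the Markov chain on $\GT_N$ in which $\la_i$ increases by one at rate $p(\ell_i)V_i^+$ and decreases by one at rate $q(\bar\ell_i)V_i^-$, where
\[
V_i^\pm(\la)=\prod_{j\ne i}\Big(1\pm\frac{\theta}{\ell_i-\ell_j}\Big).
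\]
We denote its semigroup by $T_t^N$.

\begin{proposition}\label{p:feller}
There is a unique Feller--Dynkin semigroup $\{T_t\}_{t\ge0}$ on $\Omega$ such that $T_t\Lambda_N^\Omega=\Lambda_N^\Omega T_t^N$ for all $N$ and $t$.
\end{proposition}

We call the associated process the \emph{boundary process}. In the two-sided case with $\theta=1$ it is the process of \cite{BO12}.

\subsection{The stochastic differential equation}
We view $\om$ as a configuration of particles $x_k\in\R$ with charges $e_k$, indexed by a set $I=I_+\sqcup I_-$:
\[
\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{k\in I_-}&\multicolumn{2}{c}{k\in I_+}\\\hline
x_k&-1-\alpha_i^-&-1+\beta_i^-&-\beta_i^+&\alpha_i^+\\
e_k&\theta&-1&-1&\theta
\end{array}
\]
Particles of charge $-1$ are called holes. For $k\in I_\pm$ put $\varsigma_k=\pm1$. The \emph{anchor} $o_k$ is $0$ on $I_+$ and $-1$ on $I_-$, and the \emph{mass} is $m_k=|e_k(x_k-o_k)|$. Let $\Omega^\circ$ be the set on which $\gamma^\pm=0$ and the $x_k$ are distinct and different from $0$ and $-1$. With
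\[
a(x)=x(1+x),\qquad H(x,y)=\frac{2xy+x+y}{x-y},\qquad \sigma_k=\sqrt{2\theta a(x_k)/e_k},
\]
we consider the system
\begin{align}
dx_k&=\sigma_k\,dB_k+b_k\,dt,\qquad k\in I,\label{sde1}\\
d\delta^\pm&=\pm\sum_{k\in I_\pm}e_k\sigma_k\,dB_k+b^\pm dt,\label{sde2}
\end{align}
where the $B_k$ are independent Brownian motions and
\begin{gather*}
b_k=-\Sigma x_k-z-z'-\varsigma_ke_k+\sum_{l\ne k}W_{kl},\qquad W_{kl}=e_l\big(H(x_k,x_l)-\varsigma_l\big),\\
b^+=zz'-\Sigma\delta^+-2\cI,\qquad b^-=ww'-\Sigma\delta^--2\cI,\qquad \cI=\sum_{k\in I_+,\,l\in I_-}\frac{m_km_l}{x_k-x_l}.
\end{gather*}
The series converge absolutely on $\Omega^\circ$, because
\begin{equation}\label{W}
W_{kl}=\frac{2(1+x_k)m_l}{x_k-x_l}\quad(l\in I_+),\qquad W_{kl}=-\frac{2x_km_l}{x_k-x_l}\quad(l\in I_-).
\end{equation}
A \emph{solution} is a continuous adapted $\Omega$-valued process $\om_t$ satisfying \eqref{sde1}--\eqref{sde2} such that, almost surely, $\om_t\in\Omega^\circ$ for almost every $t$, and $\cI$ and each $\sum_l|W_{kl}|$ are locally integrable in time. The starting point need not lie in $\Omega^\circ$.

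\begin{theorem}\label{t:sde}
For every $\theta>0$ and every starting point in $\Omega$, the system \eqref{sde1}--\eqref{sde2} has a strong solution, and pathwise uniqueness holds. The solution is the boundary process.
\end{theorem}

Equation \eqref{sde2} cannot be dropped, since \eqref{sde1} does not involve $zz'$ or $ww'$. These two numbers prescribe the flux of mass out of the accumulation points $0$ and $-1$. The interaction of two species is of the deformed Calogero--Moser type of \cite{SV04}.

Strong solutions with logarithmic interaction were obtained near equilibrium by Osada and Tanemura \cite{OT20}, and for balanced initial data in the bulk by Tsai \cite{Tsa16}, who used monotonicity. Assiotis and Mirsajjadi \cite{AM24} constructed weak solutions for another boundary process, and showed that the equations for its particles have many solutions. Our passage from an analytic function to its singularities follows the point of view of \cite{AM24,AM26,HZ}.

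The main difficulty is uniqueness. The drift is monotone, so the $\ell^1$ distance between two solutions can grow only through the accumulation points. But the flux through every scale is of order one. We show that the dissipation of this distance is summable over scales. Two solutions are therefore almost ordered near an accumulation point, and for ordered solutions the two fluxes cancel by \eqref{sde2}. The idea that a coupling becomes locally ordered comes from hydrodynamic limits \cite{Rez91}.

\subsection{Smoothing and convergence to equilibrium}
The proof of uniqueness uses the following theorem. Put
\[
\|\om-\tilde\om\|=\sum_k|m_k-\tilde m_k|+|\gamma^+-\tilde\gamma^+|+|\gamma^--\tilde\gamma^-|.
\]

\begin{theorem}\label{t:tv}
(i) There is a constant $C$ such that, for all $t>0$ and $\om,\tilde\om\in\Omega$,
\begin{equation}\label{tv}
\|T_t(\om,\cdot)-T_t(\tilde\om,\cdot)\|_{\rm TV}\le\frac{Ce^{-\Sigma t}}{t\wedge1}\,\|\om-\tilde\om\|.
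\end{equation}
Moreover, $\om\mapsto T_t(\om,\cdot)$ is continuous from $\Omega$ to the total variation norm.

(ii) There is a unique invariant probability measure $\mm$. It is reversible and has full support. For all $\om\in\Omega$ and $t>0$ we have $T_t(\om,\cdot)\ll\mm$. As $t\to\infty$, the distance $\|T_t(\om,\cdot)-\mm\|_{\rm TV}$ tends to zero, and it is $O(e^{-\Sigma t})$ if $\Sigma>0$.
\end{theorem}

For the diffusions on the Thoma simplex, transition densities, full support and the vanishing of $\gamma$ are known \cite{Kor18,Ols18,Kor24}. Those densities come from an expansion in polynomial eigenfunctions, whereas we use a coupling.

\subsection{Type BC and the Pickrell diffusion}
Now let $\theta=1$, $\sa\ge\sbb\ge-\frac12$, $z'=\bar z\notin\R$ and $z+z'+\sbb>-1$. Cuenca's process with parameters $(z,z',\sa,\sbb)$ lives on the same set as our one-sided process. Its definition is recalled in Section \ref{s:6}.

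\begin{theorem}\label{t:bc}
The change of variables
\begin{equation}\label{quad}
\alpha_i\mapsto\alpha_i(2+\alpha_i),\qquad\beta_i\mapsto\beta_i(2-\beta_i),\qquad\gamma\mapsto2\gamma
\end{equation}
takes Cuenca's process to the one-sided boundary process with parameters $(z,z',0,\sbb)$. In particular, Cuenca's process does not depend on $\sa$, and Theorems \ref{t:sde} and \ref{t:tv} apply to it in the new coordinates.
\end{theorem}

The invariant measures therefore correspond as well. This accounts for the appearance of the hypergeometric kernel of \cite{BO05} in type BC, which was found by computation in \cite{Cue18b} and left unexplained there.

The boundary Pickrell process with parameter $\mathfrak s$ is a Feller--Dynkin process on the space $\Omega^{\rm P}$ of pairs $(\boldsymbol a,\delta)$ with $a_1\ge a_2\ge\dots\ge0$ and $\sum a_i\le\delta$. We normalise its coordinates as in \cite[Section 5]{BK}. For one-sided $\om$, put $\iota_\kappa\om=(\alpha^+/\kappa,\delta^+/\kappa)\in\Omega^{\rm P}$.

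\begin{theorem}\label{t:pick}
Fix $\sa,\sbb$ and $\mathfrak s=z+z'+\sbb>-1$, and let $\kappa=zz'\to\infty$. Let $\om^\kappa_t$ be Cuenca's process in the coordinates \eqref{quad}. If $\iota_\kappa\om_0^\kappa\to\varpi\in\Omega^{\rm P}$, then $\iota_\kappa\om^\kappa$ converges in distribution in $C([0,\infty),\Omega^{\rm P})$ to the boundary Pickrell process with parameter $\mathfrak s$ started at $\varpi$.
\end{theorem}

\subsection{Organisation of this paper}
Section \ref{s:2} constructs the boundary process. Section \ref{s:3} proves weak existence and uniqueness in law. Section \ref{s:4} proves Theorem \ref{t:tv}, and Section \ref{s:5} completes the proof of Theorem \ref{t:sde}. Section \ref{s:6} treats type BC and the Pickrell limit.

\section{Construction of the boundary Feller--Dynkin processes}\label{s:2}

\subsection{The Feller boundary}
Write $\Lambda_M^N$ for products of links, $|\la|=\sum\la_i$ and $\|\la\|=\sum|\la_i|$. Let $\la^\pm$ be the partitions formed by the positive and negative parts of $\la$. Define $\rr_N:\GT_N\to\Omega$ by
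\[
\theta\alpha_i^\pm=(\la_i^\pm-i+1)_+/N,\qquad\beta_i^\pm=((\la^\pm)'_i-i)_+/N,\qquad\delta^\pm=|\la^\pm|/N.
\]
We use two theorems of Okounkov and Olshanski \cite[Theorems 1.1 and 1.3]{OO98}, the second combined with \cite[Theorem 9.2]{Ols03}.
\begin{enumerate}
\item[(B1)] For $\la(N)\in\GT_N$, the vectors $\Lambda^N_M(\la(N),\cdot)$ converge to a probability vector for every $M$ if and only if $\rr_N\la(N)$ converges to some $\om\in\Omega$. The limits are then $\Lambda_M^\Omega(\om,\cdot)$.
\item[(B2)] Every coherent system of probability measures equals $\{\mu\Lambda_N^\Omega\}_N$ for a unique probability measure $\mu$ on $\Omega$.
\end{enumerate}
The map $\om\mapsto\Phi(\cdot\,;\om)$ is injective and continuous.

Put $\vartheta_i=u_i\partial/\partial u_i$. The Jack polynomials are orthogonal on $\T^N$ and satisfy $\mathcal HJ_\la=E(\la)J_\la$, where
\[
\mathcal H=\sum_i\vartheta_i^2+\theta\sum_{i\ne j}\frac{u_i+u_j}{u_i-u_j}\vartheta_i,\qquad E(\la)=\sum_i\la_i(\la_i+\theta(N+1-2i))\ge\sum_i\la_i^2 .
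\]
Moreover, $J_\la$ is the generating function of an exchangeable random vector $n\in\Z^N$ with sum $|\la|$, and $n_1$ has law $\Lambda_1^N(\la,\cdot)$. Evaluation at $1^N$ gives $E(\la)=\E[\sum n_i^2+\theta\sum_{i<j}(n_i-n_j)^2]$. Hence
\begin{equation}\label{V}
V(\la):=1+\E n_1^2=1+\frac{E(\la)+\theta|\la|^2}{N+\theta N^2}.
\end{equation}
It follows that $\Lambda_N^\Omega V<\infty$, and that the second series in \eqref{links} converges in $C^2(\T^N)$. Also $V(\la(N))$ is bounded when $\|\la(N)\|=O(N)$.

\begin{lemma}\label{l:link}
Each $\Lambda_N^\Omega(\cdot,\la)$ is continuous and vanishes at infinity.
\end{lemma}
\begin{proof}
Continuity follows from orthogonality. Since $\Lambda_1^\Omega(\om,n)\ge\Lambda_N^\Omega(\om,\la)\Lambda_1^N(\la,n)$, it remains to treat $N=1$. Let $v=\sum_\pm\big(\gamma^\pm+\sum_i(\theta\alpha_i^\pm+\beta_i^\pm(1-\beta_i^\pm))\big)$. Computing the modulus of each factor gives $|\Phi(u)|^2\le(1+v|u-1|^2/\theta)^{-\theta}$ on $\T$. This settles the case $v\to\infty$. If $v$ stays bounded, so does the variance of $\Lambda_1^\Omega(\om,\cdot)$. One of $\beta_1^\pm$ is at most $\frac12$, and the corresponding $\delta^\pm$ is at most $2v$. So the mean $\delta^+-\delta^-$ escapes to infinity with $\om$, and Chebyshev's inequality applies.
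\end{proof}

\subsection{Intertwining relations}
Define
\[
D_N=\sum_i\big\{(u_i-1)p(\vartheta_i)+(u_i^{-1}-1)q(\vartheta_i)\big\}+2\theta\sum_{i\ne j}\frac{(u_i-1)(u_j-1)}{u_i-u_j}\vartheta_i .
\]

\begin{lemma}\label{l:D}
We have $D_NJ_\la=\sum_\mu Q_N(\la,\mu)J_\mu$ and $Q_{N+1}\Lambda_N^{N+1}=\Lambda_N^{N+1}Q_N$. Furthermore,
\begin{gather}
-Q_N(\la,\la)=2E(\la)+(w+w'-z-z')|\la|+N(zz'+ww')\le CN^2V(\la),\label{rate}\\
\sum_iV_i^\pm=N,\qquad\sum_i\ell_iV_i^+=\sum_i\bar\ell_iV_i^-=|\la|.\label{sum}
\end{gather}
\end{lemma}
\begin{proof}
Let $\la^{(i)}$ be $\la$ with $\la_i$ increased by one. The Pieri rule \cite[Chapter VI]{Mac95} reads $(\sum u_i)J_\la=\sum V_i^+J_{\la^{(i)}}$. The eigenvalue of $\hat{\mathcal H}=\frac12\big(\mathcal H-(1+\theta(N-1))\sum\vartheta_i\big)$ increases by $\ell_i$ from $\la$ to $\la^{(i)}$. By differentiation,
\[
\Big[\hat{\mathcal H},\sum u_i\Big]=\sum u_i\vartheta_i,\qquad\Big[\hat{\mathcal H},\sum u_i\vartheta_i\Big]=\sum u_i\vartheta_i^2+2\theta\sum_{i\ne j}\frac{u_iu_j}{u_i-u_j}\vartheta_i .
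\]
These operators send $J_\la$ to $\sum\ell_iV_i^+J_{\la^{(i)}}$ and $\sum\ell_i^2V_i^+J_{\la^{(i)}}$. So the upward jumps are produced by $\sum u_ip(\vartheta_i)+2\theta\sum\frac{u_iu_j}{u_i-u_j}\vartheta_i$. By the inversion $u\mapsto u^{-1}$, the downward jumps are produced by $\sum u_i^{-1}q(\vartheta_i)+2\theta\sum\frac1{u_i-u_j}\vartheta_i$.

The sum of these two operators minus $D_N$ is $2\mathcal H+(w+w'-z-z')\sum\vartheta_i+N(zz'+ww')$, which is diagonal. Since $D_NJ_\la(1^N)=0$, we obtain the first identity and \eqref{rate}. Setting $u_{N+1}=1$ turns $D_{N+1}$ into $D_N$, which gives the intertwining. Finally, \eqref{sum} is the value at $1^N$ of the first two Pieri formulas and their inversions.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:feller}]
By Lemma \ref{l:D} and the case $N=1$,
\begin{equation}\label{lin}
Q_N|\la|=N(zz'-ww')-\Sigma|\la|,\qquad|Q_NV|\le CV,
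\end{equation}
with $C$ independent of $N$. For fixed $N$ the rates are $O(V)$ and the jumps of $V$ are $O(V^{1/2})$, so $Q_NV^{-1}\le C_NV^{-1}$. Thus the chain does not explode, $T_t^NV\le e^{Ct}V$, and $T_t^N$ is Feller--Dynkin.

We shall use repeatedly that a non-explosive forward equation has only one solution in probability vectors with given initial value. Indeed, any such solution dominates the minimal one. By Dynkin's formula, $\delta_\la T_t^{N+1}\Lambda_N^{N+1}$ solves the forward equation for $Q_N$. Hence $T_t^{N+1}\Lambda_N^{N+1}=\Lambda_N^{N+1}T_t^N$. The construction of \cite[Proposition 2.4]{BO12} now applies, as its proof needs only (B2) and Lemma \ref{l:link}.
\end{proof}

The next lemma is an approximation result of the type proved for $\theta=1$ in \cite{Ols15}.

\begin{lemma}\label{l:appr}
If $\mu_N\Lambda_M^N\to\mu\Lambda_M^\Omega$ for every $M$, where $\mu_N$ and $\mu$ are probability measures, then $(\rr_N)_*\mu_N\to\mu$ weakly. In particular, if $\rr_N\la(N)\to\om$, then $(\rr_N)_*T_t^N(\la(N),\cdot)\to T_t(\om,\cdot)$.
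\end{lemma}
\begin{proof}
Let $\la$ have law $\mu_N$. The arrays $(\Lambda_M^N(\la,\cdot))_M$ take values in a compact product space. Along a subsequence we may assume that they converge almost surely. The limiting vectors have expected mass one, so they are probability vectors. By (B1), $\rr_N\la$ converges almost surely, and by (B2) its limit has law $\mu$. The last assertion follows from (B1) and the intertwining relations.
\end{proof}

\subsection{The martingale problem}
\begin{lemma}\label{l:mp}
The boundary process has continuous paths, and
\begin{equation}\label{mp}
F_u(\om_t)-\int_0^tD_NF_u(\om_s)\,ds
\end{equation}
is a martingale for $u\in\T^N$. In the one-sided case this holds whenever all $|u_i|\le1$. Conversely, a continuous process for which \eqref{mp} is a local martingale, for all $N$ and a dense set of $u\in\T^N$, is the boundary process.
\end{lemma}
\begin{proof}
For these $u$, the function $f(\la)=J_\la(u)$ satisfies $|f|\le1$ and $|Q_Nf|\le C_NV$. Applying $\Lambda_N^\Omega$ to Dynkin's formula for $f$ gives the martingale property.

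For continuity we argue as in \cite{BE85}. Let $Y_t$ be the real or imaginary part of $\Phi(u;\om_t)$. Since $D_N$ is a sum of one-body and two-body operators, there are processes $b,c$, integrable on bounded time intervals in expectation, such that $G(Y)-\int(G'(Y)b+G''(Y)c)\,ds$ is a martingale for every polynomial $G$. For a partition $(t_j)$ of $[0,t]$ we obtain
\[
\E\sum_j(Y_{t_{j+1}}-Y_{t_j})^4\le C\,\E\sum_j\int_{t_j}^{t_{j+1}}(Y_s-Y_{t_j})^2(|b_s|+|c_s|)\,ds .
\]
The right-hand side tends to zero with the mesh, so $Y$ has no jumps. Countably many $u$ separate the points of $\Omega$.

For the converse, stop the process on leaving a compact set. Then \eqref{mp} is a martingale for all $u\in\T^N$. By orthogonality, so is $\Lambda_N^\Omega(\om_t,\la)-\int_0^t(\Lambda_N^\Omega Q_N)(\om_s,\la)\,ds$. Its terms are bounded, so the stopping can be removed. Thus the conditional expectation of $\Lambda_N^\Omega(\om_{s+t},\cdot)$ given the past at time $s$ solves the forward equation, and equals $\Lambda_N^\Omega(\om_s,\cdot)T_t^N$. We conclude by (B2).
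\end{proof}

\section{Weak existence and uniqueness in law}\label{s:3}

From now on, processes are stopped at the exit time $\zeta$ from a large compact set whenever convenient, and constants may depend on this set. The reflection $x\mapsto-1-x$ exchanges $I_+$ with $I_-$ and $(z,z')$ with $(w,w')$. We therefore write arguments concerning an anchor only for the anchor $0$.

\subsection{Linear statistics}
For smooth $f$ put
\begin{align}
\langle f\rangle&=\gamma^+f'(0)-\gamma^-f'(-1)+\sum_ke_k(f(x_k)-f(o_k))\notag\\
&=\delta^+f'(0)-\delta^-f'(-1)+\sum_ke_k\big(f(x_k)-f(o_k)-f'(o_k)(x_k-o_k)\big).\label{stat}
\end{align}
In the variable $\xi=1/(u-1)$ we have $\psi(\xi):=\log\Phi=\langle-\log(\xi-\cdot)\rangle$. Since $u\partial_u=-a(\xi)\partial_\xi$,
\[
g(\xi):=u\partial_u\psi=\delta^+-\delta^-+\int\frac{\nu(dx)}{\xi-x},\qquad\nu=\gamma^+\delta_0+\gamma^-\delta_{-1}+\sum_ke_ka(x_k)\delta_{x_k}\ge0 .
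\]
By polynomial approximation, $\langle f\rangle$ and $\nu$ are continuous in $\om$. Let
\[
\Theta(\xi)=\frac{p(g(\xi))}\xi-\frac{q(g(\xi))}{1+\xi}+(\theta-1)g'(\xi),\qquad\cA f=\frac1{2\pi i}\oint f'(\xi)\Theta(\xi)\,d\xi ,
\]
for $f$ analytic near $\{0,-1\}\cup\operatorname{supp}\nu$, with a contour around this set. Then $\cA f$ is a combination of integrals, against $\nu$ and $\nu\otimes\nu$, of divided differences of $f'$ of order at most three. So it extends to a jointly continuous function of $f\in C^4$ and $\om$.

\begin{lemma}\label{l:weak}
A continuous process is the boundary process if and only if, for all smooth $f$, the process $M^f=\langle f\rangle-\int\cA f\,dt$ is a local martingale and $d\langle M^f,M^h\rangle=2\theta\int f'h'\,d\nu\,dt$.
\end{lemma}
\begin{proof}
By It\^o's formula, \eqref{mp} says that $\Phi(u)$ has drift $D_1\Phi(u)$ and that
\[
d\langle\Phi(u),\Phi(v)\rangle=2\theta\frac{(u-1)(v-1)}{u-v}(u\partial_u-v\partial_v)\Phi(u)\Phi(v)\,dt .
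\]
For $u,v\ne\pm1$ this is equivalent to the following statement: $\psi(\xi)$ has drift $\Theta(\xi)$, and $d\langle\psi(\xi),\psi(\eta)\rangle=-2\theta\frac{g(\xi)-g(\eta)}{\xi-\eta}dt$. That is the stated condition for $f=-\log(\xi-\cdot)$, which proves sufficiency. For necessity, stop the process and continue analytically in $\xi$. Expansion at $\xi=\infty$ gives polynomial $f$, and approximation in $C^4$ gives smooth $f$.
\end{proof}

A \emph{cut} is a finite set $K\subset I_+$ consisting of initial segments of the two sequences in $I_+$. Define its charge, tail mass and flux by
\[
e_K=\sum_{k\in K}e_k,\qquad\tau_K=\delta^+-\sum_{k\in K}m_k,\qquad\phi_K=\sum_{k\in K,\,l\in I_+\setminus K}\phi_{kl},
\]
where $\phi_{kl}=e_kW_{kl}=2|e_k|(1+x_k)m_l/|x_k-x_l|\ge0$. Let $\cI_K$ be the part of $\cI$ with $k\in I_+\setminus K$. Since $H$ is antisymmetric,
\begin{equation}\label{tail}
b^+-\sum_{k\in K}e_kb_k=p(-e_K)-\phi_K-\Sigma\tau_K-2\cI_K .
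\end{equation}

Call $\om$ \emph{finite} if $\gamma^\pm=0$, and only finitely many particles have positive mass, at distinct points other than $0,-1$. Such points are dense in $\Omega$. For them $\Theta$ is rational, and its partial fraction expansion is
\[
\Theta(\xi)=\sum_{k:\,m_k>0}\Big\{\frac{\theta a(x_k)}{(\xi-x_k)^2}+\frac{e_kb_k}{\xi-x_k}\Big\}+\frac{p(g(0))}\xi-\frac{q(g(-1))}{1+\xi}.
\]
To check it, write $g=e_ka(x_k)/(\xi-x_k)+g_k+\cdots$ near $x_k$. The double pole has coefficient $(e_k^2-(\theta-1)e_k)a(x_k)=\theta a(x_k)$. The residue is $e_k$ times
\begin{equation}\label{res}
2g_k-e_ka'(x_k)-z-z'-\Sigma x_k=b_k .
\end{equation}
If $K$ is the set of particles of positive mass in $I_+$, then $g(0)=-e_K$. So \eqref{tail} and its reflection give, for finite $\om$,
\begin{equation}\label{Af}
\cA f=f'(0)b^+-f'(-1)b^-+\sum_{k:\,m_k>0}\big\{e_k(f'(x_k)-f'(o_k))b_k+\theta a(x_k)f''(x_k)\big\}.
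\end{equation}
By truncation, \eqref{Af} also holds on $\Omega^\circ$ when $f'$ is constant near each anchor.

\subsection{Existence}
\begin{proposition}\label{p:exist}
The boundary process is a solution, from every starting point.
\end{proposition}
\begin{proof}
By an It\^o process we mean a continuous semimartingale whose drift and bracket are absolutely continuous. Statements proved while $\om_t$ stays in a neighbourhood of a given point are patched together using path continuity and countable covers.

\emph{Step 1: $\gamma^\pm=0$ at almost every time.} Let $\xi=i\ep\to0$. The quantities $\xi\psi$, $\xi g$ and $\xi^2g'$ are bounded, and $\xi g\to\gamma^+$. So $\xi^3\psi$ and its bracket tend to zero, while its drift $\xi^3\Theta$ tends boundedly to $(\gamma^+)^2$. Hence $\int(\gamma^+)^2dt=0$.

\emph{Step 2: particles away from the anchors.} Suppose that in $\om^*$ exactly $n$ particles, of charge $e$, occupy a point other than $0,-1$. Denote them by $x_1\ge\dots\ge x_n$. Near $\om^*$ their power sums are linear statistics. By Lemma \ref{l:weak} and \eqref{res}, a symmetric polynomial $\Psi(x_1,\dots,x_n)$ is an It\^o process there, with bracket rate $\sum\sigma_k^2(\partial_k\Psi)^2$ and drift
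\begin{equation}\label{cluster}
\sum_k\Big(\frac{\theta a(x_k)}e\partial_k^2+\tilde b(x_k;\om)\partial_k\Big)\Psi+2e\sum_{k<l}\frac{a(x_l)\partial_k\Psi-a(x_k)\partial_l\Psi}{x_k-x_l},
\end{equation}
where $\tilde b$ is bounded. By approximation in $C^2$ this extends to all smooth symmetric $\Psi$. For $1\le r<n$ take
\[
\Psi_\ep=\ep\log\sum_{|S|=r}\exp\Big(\ep^{-1}\sum_{k\in S}x_k\Big)\longrightarrow x_1+\dots+x_r .
\]
Regard $S$ as a random set with these weights, and put $\Delta=x_r-x_{r+1}$. Then $\partial_k\Psi_\ep=\mathbb P(k\in S)$, and for $k<l$,
\[
R_{kl}:=\frac{\partial_k\Psi_\ep-\partial_l\Psi_\ep}{x_k-x_l}=\mathbb P(k\in S,\,l\notin S)\,\frac{1-e^{-(x_k-x_l)/\ep}}{x_k-x_l}.
\]
The event $S\ne\{1,\dots,r\}$ has probability at most $Ce^{-\Delta/\ep}$. Hence $R_{kl}$ and $\partial_k^2\Psi_\ep$ lie in $[0,C/\Delta]$, and they converge when $\Delta>0$. Also $\liminf R_{r,r+1}\ge c/\Delta$, including when $\Delta=0$.

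Up to a bounded term, \eqref{cluster} is a combination of these quantities with coefficients bounded above and below by positive constants. Fatou's lemma gives $\E\int dt/\Delta<\infty$. Dominated convergence then shows that $x_1+\dots+x_r$ is an It\^o process.

Thus, while $x_k$ is away from the anchors, it is an It\^o process, it is simple at almost every time, and $\sum_l|W_{kl}|$ is integrable. The case $n=1$ and Step 1 identify its drift as $b_k$ and its bracket rate as $\sigma_k^2$.

\emph{Step 3: integrability near the anchors.} Moving finitely many holes from $I_-$ to $I_+$ changes $W_{kl}$ only by constants. We may therefore assume here that, on our compact set, all particles of $I_-$ lie to the left of $-3/4$. Let $K$ be an initial segment of one sequence in $I_+$. Let $\chi_\ep(0)=0$ and $\chi_\ep'(y)=\eta(y)\chi(y/\ep)$. Here $\eta\ge0$ equals $1$ on $[0,\frac14]$ and vanishes beyond $\frac12$, while $\chi$ is non-decreasing, vanishes near $0$ and equals $1$ beyond $1$.

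Consider the drift of $\sum_{k\in K}\chi_\ep(|x_k|)$. The functions $\chi_\ep'$ and $y\chi_\ep''$ are bounded uniformly in $\ep$. Hence so are the second-order terms and, by \eqref{W}, the symmetrised contribution of each pair in $K$. A particle $l\in I_+\setminus K$ contributes $\chi_\ep'(|x_k|)|W_{kl}|\ge0$. By monotone convergence,
\[
\int\eta(|x_k|)1_{\{x_k\ne0\}}\sum_{l\in I_+\setminus K}|W_{kl}|\,dt<\infty\qquad(k\in K).
\]
If $l$ precedes $k$ in the same sequence, then $W_{kl}+W_{lk}=-2e_k$. Together with Step 2, this shows that $\sum_l|W_{kl}|$ is integrable over the times when $x_k\notin\{0,-1\}$.

Now approximate the identity by functions which are constant near the anchors, with the same derivative bounds. Dominated convergence shows that $x_k$ is an It\^o process with drift $1_{\{x_k\ne0,-1\}}b_k$ and bracket rate $\sigma_k^2$. Finally, $2m_km_l/(x_k-x_l)=|e_kW_{kl}|=|e_lW_{lk}|$ for $k\in I_+$ and $l\in I_-$. Only boundedly many particles are at distance more than $\frac14$ from their anchors, so $\cI$ is integrable as well.

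\emph{Step 4: no time is spent at the anchors.} First suppose that in $\om^*$ we have $\gamma^+=0$ and no particles accumulate at $0$, except those of the set $K_0$ which sit there. Near $\om^*$, the function $Y=\gamma^++\sum_{k\in K_0}|e_kx_k|$ is a linear statistic plus a constant. Its bracket rate is at most $CY$. Its drift is continuous, and at $\om^*$ it equals $\operatorname{Res}_0\Theta=p(g(0))$. This number is positive, since $-g(0)\in\Z+\theta\Z$ is the order of $\Phi$ at $\xi=0$. It\^o's formula for $\ep(1-e^{-Y/\ep})$, with $\ep\to0$, shows that no time is spent in $\{Y=0\}$ near $\om^*$. In the one-sided case the same argument excludes $j\ge1$ holes at $-1$, because $q(j)>0$.

Next suppose that in $\om^*$ particles of one charge accumulate at $0$, and some particle of the other charge sits at $0$. Let $k$ be the outermost such particle, put $y=|x_k|$, and relabel as in Step 3. By \eqref{W}, the particles preceding $k$ and those of $I_-$ exert a bounded force near $\om^*$. All others push $x_k$ away from $0$, and each $l$ of the opposite charge with $y\le|x_l|\le\frac14$ does so with force at least $c>0$. So on a small neighbourhood $\mathcal N$ of $\om^*$, the drift of $y$ on $\{y>0\}$ exceeds any prescribed constant, while its bracket rate is at most $Cy$.

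We may thus assume that $\log y$ has non-negative drift and that $\sqrt y$ has drift at least $y^{-1/2}$. From a starting point in $\mathcal N$ with $y>0$, the process $y$ stays positive until the exit time $\zeta_{\mathcal N}$, and $\E\int_0^{\zeta_{\mathcal N}}y^{-1/2}dt\le1$. This functional of the path is lower semicontinuous, and the law of a Feller--Dynkin process is continuous in its starting point. The bound therefore holds on all of $\mathcal N$. By the Markov property, no time is spent in $\mathcal N\cap\{y=0\}$.

In the remaining case both species accumulate at $0$, and then no particle sits there. Hence $\om_t\in\Omega^\circ$ for almost every $t$.

\emph{Step 5: the Brownian motions and the masses.} Near a point of $\Omega^\circ$, each $x_k$ is a linear statistic. By Lemma \ref{l:weak}, the martingale parts of the $x_k$ are orthogonal, so they equal $\int\sigma_kdB_k$ for independent Brownian motions. Comparing brackets gives $M^f=\sum_k\int e_kf'(x_k)\sigma_kdB_k$. Take $f'=1$ near $0$ and $f'=0$ near $-1$. The last sum in \eqref{stat} is then finite on compact sets. Subtracting it from $\langle f\rangle$ and using \eqref{Af}, we obtain \eqref{sde2}.
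\end{proof}

\subsection{Uniqueness in law}
Let $K_n^+$ be the cut consisting of the first $n$ particles of charge $\theta$ and the first $\lfloor\theta n\rfloor$ holes. Its charge lies in $[0,1)$. Let $K_n^-$ be its reflection and $K_n=K_n^+\cup K_n^-$. We write $\phi_n$ and $\tau_n$ for the flux and tail mass of $K_n^+$. For any solution, $\tau_n$ has drift \eqref{tail} and bounded bracket rate up to time $\zeta$. Hence
\begin{equation}\label{L2}
\sup_n\E\Big(\int_0^{t\wedge\zeta}(\phi_n+\cI)\,ds\Big)^2<\infty .
\end{equation}
The bound for $\cI$ comes from the empty cut.

\begin{proposition}\label{p:law}
Every solution has the law of the boundary process.
\end{proposition}
\begin{proof}
Restrict the last sum in \eqref{stat} to $K_n$ and apply It\^o's formula. As $n\to\infty$, the resulting process tends to $\langle f\rangle$. Its martingale part tends to $\sum\int e_kf'(x_k)\sigma_kdB_k$, which has the required brackets.

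Let $\om^{(n)}$ be the finite configuration obtained by deleting the masses outside $K_n$. By \eqref{Af}, the drift differs from $\cA f(\om^{(n)})$ by at most
\[
C\sum_\pm|b^\pm(\om)-b^\pm(\om^{(n)})|+C\sum_{k\in K_n,\,l\notin K_n}m_k|W_{kl}|.
\]
The first term tends to zero in $L^1(dt)$. So does the part of the second with $k\in K_j$, for fixed $j$. For $k\notin K_j$ we have $m_k\le C/j$, so the remaining part is at most $C/j$ times the sum of $\cI$ and the two fluxes. By \eqref{L2} it is negligible. Since $\cA f(\om^{(n)})\to\cA f(\om)$ boundedly, Lemma \ref{l:weak} applies.
\end{proof}

\section{Couplings and the invariant measure}\label{s:4}

\subsection{A coalescing coupling}
The factor $V_i^+$ is non-decreasing in each $\la_j$ with $j\ne i$, and $V_i^-$ is non-increasing. For $\mu\le\la$ coordinatewise, we couple the two chains as follows. Rows of different lengths move independently. Rows of equal length move together at the smaller of the two rates, and the excess rate moves one chain alone. This preserves the order. By \eqref{lin}, $Z_t=(|\la_t|-|\mu_t|)/N$ has drift $-\Sigma Z_t$, so
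\begin{equation}\label{contr}
\E Z_t=e^{-\Sigma t}Z_0 .
\end{equation}

\begin{lemma}\label{l:coal}
For large $N$ we have $\mathbb P(Z_t\ne0)\le Ce^{-\Sigma t}Z_0/(t\wedge1)$, with $C$ independent of $N$.
\end{lemma}
\begin{proof}
We first show that $Z$ jumps at rate at least $cN^2Z$ when $Z\le\frac14$. Let $s=\lceil N/2\rceil$, $R=\lfloor\theta N/8\rfloor$ and $j=\max(-R,\min(\la_s,R))$.

If $\la_i>j$, then $j=R$ or $i<s$. In both cases $\bar\ell_i(\la)\ge R$. If $\mu_i<j$, then $j=-R$ or $j\le\la_s$. In the second case all rows from $i$ to $s$ differ, which forces $i-1\ge N/4$. In both cases $\ell_i(\mu)\le-R$. For these rows, and large $N$,
\[
q(\bar\ell_i(\la))\ge\tfrac R4(\bar\ell_i(\la)-j),\qquad p(\ell_i(\mu))\ge\tfrac R4(j-\ell_i(\mu)),
\]
respectively. Apply \eqref{sum} to $\la\vee j$ and $\mu\vee j$, and subtract. By monotonicity, the rows on which they agree contribute non-positively, and $V_i^-(\la\vee j)\le V_i^-(\la)$ when $\la_i>j$. Thus
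\[
|\la\vee j|-|\mu\vee j|\le\sum_{i:\,\la_i>\mu_i\vee j}(\bar\ell_i(\la)-j)V_i^-(\la).
\]
In the same way, $|\la\wedge j|-|\mu\wedge j|\le\sum_{i:\,\mu_i<\la_i\wedge j}(j-\ell_i(\mu))V_i^+(\mu)$. The two left-hand sides add up to $NZ$. So the rows of different lengths jump at total rate at least $RNZ/4$, as claimed.

Now let $t\le1$ and $v(r)=A/(t-r+A/N)$, where $N\ge A\ge\max(8,9/c)$. Then $A/2\le v\le N$. We have $1-e^{-y}\le y-y^2/3$ for $|y|\le1$. Hence, while $Z\le\frac14$, the drift of $1-e^{-v(r)Z_r}$ is at most
\[
e^{-vZ}Z\,(v-cv^2/3+v^2/A)\le0 .
\]
This process is at least $\frac12$ when $Z>\frac14$, and also when $r=t$ and $Z\ne0$. Optional stopping gives $\mathbb P(Z_t\ne0)\le2AZ_0/t$. For $t>1$, use \eqref{contr} at time $t-1$ first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tv} (i)]
Compare two arbitrary signatures with their minimum. Lemma \ref{l:coal} then gives \eqref{tv} on $\GT_N$, with $\|\la-\tilde\la\|/N$ on the right. For finite $\om$, take $\la^\pm$ to be the union of the diagram with rows $\lfloor\theta N\alpha_i^\pm\rfloor$ and the diagram with columns $\lfloor N\beta_i^\pm\rfloor$. Lemma \ref{l:appr} and lower semicontinuity of total variation yield \eqref{tv} for finite points.

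General points are limits of finite ones without increase of distance in the limit. Indeed, we can truncate, replace $\gamma^\pm$ by many small particles, reorder, and perturb slightly. So \eqref{tv} follows from the Feller property.

Let $\om^n\to\om$. Choose $s\in(0,t)$ such that $\gamma^\pm=0$ almost surely under $T_s(\om,\cdot)$. We can couple $T_s(\om^n,\cdot)$ and $T_s(\om,\cdot)$ so that the configurations converge almost surely. By Scheff\'e's lemma they converge in $\|\cdot\|$. Now apply \eqref{tv} at time $t-s$.
\end{proof}

\subsection{Integration by parts}
The chain on $\GT_1$ is positive recurrent, since $\Sigma>-1$. By Lemma \ref{l:link}, the measures $T_t(\om,\cdot)$ are therefore tight as $t\to\infty$, and an invariant probability measure $\mm$ exists. Each $T_t^N$ is irreducible with invariant law $\mm\Lambda_N^\Omega$, and hence ergodic. By (B2), $\mm$ is unique and $T_t(\om,\cdot)\to\mm$ weakly. Proposition \ref{p:exist} gives $\mm(\Omega^\circ)=1$.

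The chain on $\GT_N$ satisfies detailed balance for the weight
\[
\prod_{i<j}\frac{\Gamma(\ell_i-\ell_j+1)\Gamma(\ell_i-\ell_j+\theta)}{\Gamma(\ell_i-\ell_j)\Gamma(\ell_i-\ell_j+1-\theta)}\prod_i\pi_i(\la_i),\qquad\frac{\pi_i(\la_i+1)}{\pi_i(\la_i)}=\frac{p(\ell_i)}{q(\bar\ell_i+1)},
\]
which is the Jack $zw$-measure of \cite{Ols03b}. So $\mm\Lambda_N^\Omega$ is reversible. By Lemma \ref{l:appr}, so is $\mm$.

Let $\nabla_k=a(x_k)\partial/\partial x_k$, where the other particles and $\gamma^\pm$ are held fixed.

\begin{lemma}\label{l:ibp}
Let $G$ be a smooth function of finitely many of the coordinates $x_l,\delta^\pm$, with compact support in $\Omega$. If $b_kG$ is bounded, then
\begin{equation}\label{ibp1}
\int(\theta\nabla_kG+e_kb_kG)\,d\mm=0 .
\end{equation}
If $G\ge0$ and $K$ is a cut, then
\begin{equation}\label{ibp2}
\int\big(\phi_K+2\cI_K+\Sigma\tau_K-p(-e_K)\big)G\,d\mm=\theta\int\sum_{l\in I_+\setminus K}\nabla_lG\,d\mm .
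\end{equation}
\end{lemma}
\begin{proof}
We use time reversal as in \cite{LZ88}. Run the stationary process, and let $Y$ be $e_kx_k$ or $\tau_K$. The Stratonovich integral $\int_0^1G\circ dY$ is a limit of symmetric Riemann sums, so it changes sign under time reversal. Its law is therefore symmetric. It is the sum of a square-integrable martingale and a drift which is bounded above, by hypothesis or by \eqref{tail}. Hence it is integrable with mean zero, and this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tv} (ii)]
Condition $\mm$ on the particles outside $K_n$. The remaining particles range over a connected open set. In \eqref{ibp1}, take $G$ to be the product of a test function of these particles and a function of the outside particles and the two tail masses. In the coordinates $r_k=\log|x_k/(1+x_k)|$, the conditional law $\mu$ then satisfies $\theta\,\partial\mu/\partial r_k=e_kb_k\mu$ for $k\in K_n$, in the sense of distributions. So $\mu$ has a smooth positive density.

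It follows that, for almost every $\om$, the support of $\mm$ contains all points of $\Omega^\circ$ which differ from $\om$ in finitely many particles. Since $n\alpha_n^\pm\to0$ and $n\beta_n^\pm\to0$, these points approximate every finite configuration. Thus $\mm$ has full support.

If $\mm(A)=0$, then the continuous function $T_t1_A$ vanishes almost everywhere, and hence everywhere. Weak convergence to $\mm$ improves to total variation by the continuity in (i). If $\Sigma>0$, then \eqref{sde2} and Fatou's lemma give $\int(\delta^++\delta^-)\,d\mm<\infty$. We may then integrate \eqref{tv} against $\mm$.
\end{proof}

\subsection{The flux at small scales}
For $k\in I_+$ put $y_k=|x_k|/(1+x_k)$. For $k$ in a cut and $l$ outside it,
\begin{equation}\label{phi}
\phi_{kl}=2|e_ke_l|\frac{y_l}{y_k\mp y_l}\ge c\min(1,y_l/y_k),
\end{equation}
with the minus sign when $k$ and $l$ belong to the same sequence. Let $\mathcal G_{n,M}$ be the set of $\om\in\Omega^\circ$ such that, for $k\in K_n^+$ and $l\in I_+\setminus K_n^+$,
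\[
y_k\le M(y_k\mp y_l)\quad\text{for all }k,l,\qquad\sum_ky_k^{-1}\sum_ly_l\le M .
\]

\begin{lemma}\label{l:flux}
Fix a starting point and $0<s<t$. As $n\to\infty$ and then $M\to\infty$,
\[
\int_s^t\phi_n1_{\{\phi_n>M\}}\,dr+\int_s^t1_{\{\om_r\notin\mathcal G_{n,M}\}}\,dr\longrightarrow0\quad\text{in probability}.
\]
\end{lemma}
\begin{proof}
By Theorem \ref{t:tv}, the law of the path on $[s,t]$ is absolutely continuous with respect to the stationary law. It thus suffices to prove the corresponding estimates under $\chi\mm$, where $\chi\ge0$ is a smooth compactly supported function of $\delta^\pm$.

Let the cut $K$ exhaust $I_+$, with $e_K$ bounded. Then $p(-e_K)$ is bounded above and below by positive constants. Taking $G=\chi$ in \eqref{ibp2} shows that $\int\chi\phi_K\,d\mm\le C$. The empty cut shows that $\chi\cI$ is integrable.

Let $h$ be smooth and constant near $0$, with $0\le h\le1$ and $|yh'(y)|\le1/L$. Let $\phi^\ep$ be a finite partial sum of $\phi_K$ in which $|x_k-x_l|$ is replaced by $|x_k-x_l|+\ep$. Differentiation gives $\sum_{l\notin K}|\nabla_l\phi^\ep|\le C\phi^\ep(1+\phi^\ep)$. Use $G=\chi h(\phi^\ep)$ in \eqref{ibp2}, and let $\phi^\ep$ increase to $\phi_K$. The terms containing $\cI_K$, $\tau_K$ and $\nabla_l\chi$ tend to zero as $K$ grows. We obtain
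\[
\limsup_K\Big|\int\chi\,(\phi_K-p(-e_K))\,h(\phi_K)\,d\mm\Big|\le C/L .
\]
Choose $h$ supported where $\phi_K\ge2p(-e_K)$ and equal to one near infinity. This shows that $\limsup_K\int\chi\phi_K1_{\{\phi_K>M\}}d\mm\to0$ as $M\to\infty$. Choose instead $h$ supported where $\phi_K\le p(-e_K)/2$ and equal to one near zero. This shows that $\limsup_K\int\chi1_{\{\phi_K<\eta\}}d\mm\to0$ as $\eta\to0$.

Outside a set of small measure, we may therefore assume that $\phi_n\le A$, and that $\phi_K\ge\eta$ for every cut $K$ differing from $K_n^+$ in at most $A'=1+A/c$ elements. Here $A$ is chosen first and then $\eta$. The first condition defining $\mathcal G_{n,M}$ follows from \eqref{phi}.

Let $y_*$ be the least $y_k$ in $K_n^+$, and $y^*$ the greatest $y_l$ outside it. By \eqref{phi}, the second condition follows once $y^*/y_*$ is bounded in terms of $A$ and $\eta$. Suppose $y^*>y_*$. Pairing each particle with one of the two extreme ones, we see from \eqref{phi} that at most $A'$ particles have $y\in[y_*,y^*]$. So this interval contains a gap $(y,Ry)$ with $R\ge(y^*/y_*)^{1/A'}$. Let $K$ be the cut at this gap. The same pairing gives $\sum_{k\in K}Ry/y_k\le2A'$ and $\sum_{l\notin K}y_l/y\le2A'$. If $R\ge2$, then $\eta\le\phi_K\le CA'^2/R$. This bounds $R$, and hence $y^*/y_*$.
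\end{proof}

\section{Pathwise uniqueness}\label{s:5}

Let $\om_t$ and $\tilde\om_t$ be solutions with the same starting point, filtration and Brownian motions. By Proposition \ref{p:law}, each is the boundary process. Let $\zeta$ be the first time that either leaves a large compact set.

\subsection{Small times}
If $\gamma^\pm>0$ initially, path continuity does not imply that the distance is small at small times. We need the following lemma.

\begin{lemma}\label{l:dust}
We have $\liminf_{s\downarrow0}\E\|\om_{s\wedge\zeta}-\tilde\om_{s\wedge\zeta}\|=0$.
\end{lemma}
\begin{proof}
Let $f$ be the total mass of a block of consecutive particles in one of the four sequences. A step of the chain changes $f\circ\rr_N$ by at most $1/N$. By \eqref{contr}, it changes $T_r^N(f\circ\rr_N)$ by at most $C/N$ for $r\le1$. Start the chain at $\la(N)$, with $\rr_N\la(N)\to\om_0$. By \eqref{V}, \eqref{rate} and \eqref{lin}, its expected jump rate is at most $CN^2$. So the martingale $T_{s-r}^N(f\circ\rr_N)(\la_r)$, $0\le r\le s\le1$, has variance at most $Cs$. Lemma \ref{l:appr} gives $\operatorname{Var}f(\om_s)\le Cs$, and therefore $\E|f(\om_s)-f(\tilde\om_s)|\le C\sqrt s$, uniformly in the block.

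Split each sequence in $K_n$ into $O(\eta^{-1}\log n)$ blocks, such that a block starting at rank $j$ has at most $1+\eta j$ elements. A non-increasing sequence satisfies $\sum_jj(m_j-m_{j+1})\le\sum_jm_j$. So replacing the masses by their block averages changes them by at most $C\eta$ in $\ell^1$. Hence, for $r\le s$,
\[
\E\Big[1_{\{r<\zeta\}}\sum_{k\in K_n}|m_k(r)-\tilde m_k(r)|\Big]\le C\eta+C\eta^{-1}\sqrt s\,\log n .
\]
Each of the first $n$ particles of charge $\theta$ has $\phi_{kl}\ge cm_l$, so $\phi_n\ge cn\tau_n$ on $\Omega^\circ$. Take $n=\lceil s^{-2}\rceil$. By \eqref{L2}, there is $r\le s$ at which the four tail masses have expectation at most $Cs$ on $\{r<\zeta\}$. Let $s\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Dissipation}
Put $d_k=e_k(x_k-\tilde x_k)$ and $J_{kl}=e_ke_l(H(x_k,x_l)-H(\tilde x_k,\tilde x_l))=-J_{lk}$. The drift of $d_k$ is $-\Sigma d_k+\sum_lJ_{kl}$. We have
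\[
\partial_yH(x,y)=\frac{2a(x)}{(x-y)^2},\qquad\partial_xH(x,y)=-\frac{2a(y)}{(x-y)^2},\qquad e_ka(x_k)\ge0 .
\]
Integrating along the segment between the two configurations, we find that $J_{kl}\le0$ when $d_k\ge0\ge d_l$. Thus, with $\sgn0=0$,
\[
\mathcal D_{kl}:=-(\sgn d_k-\sgn d_l)J_{kl}\ge0 .
\]
The bracket rate of $d_k$ is at most $C|d_k|$, so its local time at zero vanishes \cite{YW71}. By Tanaka's formula, $\sum_{k\in K_n}|d_k|$ has drift
\begin{equation}\label{tanaka}
-\Sigma\sum_{k\in K_n}|d_k|-\sum_{\{k,l\}\subset K_n}\mathcal D_{kl}+\sum_{k\in K_n,\,l\notin K_n}\sgn(d_k)J_{kl}.
\end{equation}
The last sum is bounded by the fluxes and by $2(\cI+\tilde\cI)$. By \eqref{L2} and monotone convergence, $\sum_{k,l}\mathcal D_{kl}$ is therefore finite at almost every time.

For $l$ ranging over $I_+\setminus K_n^+$, define
\[
P^\pm=\sum_l(d_l)_\pm,\qquad D=\tau_n-\tilde\tau_n,\qquad S=\tau_n+\tilde\tau_n,\qquad\mu_n=\frac{\min(P^+,P^-)}S .
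\]
At almost every time $D=P^+-P^-$. For large $n$, these particles satisfy $y_l\asymp m_l$ and $|y_l-\tilde y_l|\asymp|d_l|$. For all $k,l\in I_+$, the difference $y_k-\tilde y_k$ has the sign of $d_k$, and
\begin{equation}\label{J}
J_{kl}=2|e_ke_l|\,\frac{y_l\tilde y_k-y_k\tilde y_l}{(y_k\mp y_l)(\tilde y_k\mp\tilde y_l)}.
\end{equation}

\begin{lemma}\label{l:order}
Almost surely, $\mu_n\to0$ at almost every time.
\end{lemma}
\begin{proof}
Let $k,l\in I_+\setminus K_n^+$ with $d_k>0>d_l$. The numerator in \eqref{J} has modulus at least $(y_k-\tilde y_k)(\tilde y_l-y_l)$, and the denominator is at most $CS^2$. Summing over such pairs gives $\sum_{k,l\notin K_n}\mathcal D_{kl}\ge cP^+P^-/S^2\ge c\mu_n^2$. The left-hand side is the tail of a convergent series.
\end{proof}

\subsection{Cancellation of the fluxes}
\begin{proposition}\label{p:gron}
For $0<s<t$, the function $\varrho(t)=\E\|\om_{t\wedge\zeta}-\tilde\om_{t\wedge\zeta}\|$ satisfies $\varrho(t)\le\varrho(s)+\int_s^t\varrho(r)\,dr$.
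\end{proposition}
\begin{proof}
Let $G$ be a smooth even convex function with $G(0)=0$ and $G'=1$ on $[e^{-L},1]$. We choose it so that $G''(\rho)\le2/(L|\rho|)$ and $G''=0$ for $|\rho|\le e^{-2L}$. Put
\[
\rho=D/S,\qquad\varkappa=G'(\rho),\qquad\Psi^+=S\,G(\rho).
\]
Define $\Psi^-$ by reflection. Then $\sum_{k\in K_n}|d_k|+\Psi^++\Psi^-$ tends boundedly to $\|\om-\tilde\om\|$ as $n\to\infty$ and then $L\to\infty$.

We apply It\^o's formula to $\Psi^+$, first with $S+\ep$ in place of $S$, and then let $\ep\to0$. The estimates below permit this limit, since $S>0$ at almost every time.

The bracket rates of $D$ and $S$ are at most $C(P^++P^-)$ and $CS$. Since $P^++P^-=(|\rho|+2\mu_n)S$, the second-order term is at most
\[
CG''(\rho)(|\rho|+2\mu_n+\rho^2)\le C/L+C_L\mu_n .
\]
The derivative in $S$ is $G-\rho G'$, whose modulus is at most $e^{-L}$. By \eqref{tail} and \eqref{L2}, its contribution is $O(e^{-L})$ in expectation.

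The derivative in $D$ is $\varkappa$. In the drift of $D$ the two terms $p(-e_K)$ of \eqref{tail} cancel, leaving
\[
-\Sigma D-\sum_{k\in K_n^+,\,l\in I_+\setminus K_n^+}J_{kl}-2(\cI_{K_n^+}-\tilde\cI_{K_n^+}).
\]
Now add \eqref{tanaka} and discard the dissipation. The terms containing $\Sigma$ total at most $\|\om-\tilde\om\|$, because $\Sigma>-1$. The remaining interactions between $I_+$ and $I_-$ are tails of the series for $\cI$ and $\tilde\cI$, so they vanish as $n\to\infty$. What is left is
\[
\mathcal E_n=\sum_{k\in K_n^+,\,l\in I_+\setminus K_n^+}(\sgn d_k-\varkappa)J_{kl}
\]
and its reflection. We always have $|\mathcal E_n|\le2(\phi_n+\tilde\phi_n)$.

Suppose that both configurations lie in $\mathcal G_{n,M}$. The numerator in \eqref{J} can be written as
\[
\min(y_k,\tilde y_k)(y_l-\tilde y_l)-y_l'(y_k-\tilde y_k),\qquad y_l'\in\{y_l,\tilde y_l\}.
\]
Since $|\varkappa|\le1$, the second term contributes non-positively to $\mathcal E_n$. For the first, we use $(\sgn d_k-\varkappa)(y_l-\tilde y_l)\le C(|d_l|-\varkappa d_l)$. The denominator is at least $y_k\tilde y_k/M^2$. Therefore
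\[
\mathcal E_n\le CM^2\sum_k\frac1{\max(y_k,\tilde y_k)}\,(P^++P^--\varkappa D)\le CM^3(\mu_n+e^{-L}),
\]
where we used $|D|-\varkappa D\le e^{-L}S$ and the second condition defining $\mathcal G_{n,M}$.

Let $\mathcal B$ be the set of times in $[s\wedge\zeta,t\wedge\zeta]$ at which one of the configurations is outside $\mathcal G_{n,M}$. For every $A$,
\[
\int_{\mathcal B}\phi_n\,dr\le A|\mathcal B|+\int_s^t\phi_n1_{\{\phi_n>A\}}\,dr ,
\]
and likewise for $\tilde\phi_n$. By Lemma \ref{l:flux}, $\int_{\mathcal B}(\phi_n+\tilde\phi_n)\,dr$ tends to zero in probability as $n\to\infty$ and then $M\to\infty$. By \eqref{L2}, it does so in $L^1$. Take expectations, and let $n$, $L$ and $M$ tend to infinity in this order. Lemma \ref{l:order} removes the terms containing $\mu_n$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sde}]
Proposition \ref{p:gron} and Gronwall's lemma give $\varrho(t)\le e^t\varrho(s)$. Hence $\varrho=0$ by Lemma \ref{l:dust}. The compact set was arbitrary, so pathwise uniqueness holds. A weak solution exists by Proposition \ref{p:exist}. It is strong by the Yamada--Watanabe theorem, in the general form of \cite{Kur07}.
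\end{proof}

\section{Boundary processes of type BC and their Pickrell limit}\label{s:6}

In this section $\theta=1$ and $w=0$. Then
\begin{equation}\label{D1}
D_1=(u-1)\big\{u(u-1)\partial^2+((1-z-z')u-1-w')\partial+zz'\big\}.
\end{equation}

\subsection{Identification of Cuenca's process}
Put $c=\sa+\sbb+1$, and let $\mathsf p_n(u)={}_2F_1(-n,n+c;\sa+1;1-u)$ be the Jacobi polynomials. Set
\[
A_n=\frac{(n+\sa+1)(n+c)}{(2n+c)(2n+c+1)},\qquad C_n=\frac{n(n+\sbb)}{(2n+c-1)(2n+c)},
\]
with $A_0=(\sa+1)/(c+1)$ and $C_0=0$. Write $l_i=\la_i+N-i$, $z_N=z+N-1$ and $z_N'=z'+N-1$.

The level $N$ chain of \cite{Cue18} is a Doob transform, by $\prod_{i<j}(l_i-l_j)(l_i+l_j+c)$, of $N$ independent birth-and-death chains. Their birth and death rates are
\begin{equation}\label{bd}
A_n(n-z_N)(n-z_N'),\qquad C_n(n+c+z_N)(n+c+z_N').
\end{equation}
This chain is non-explosive. We denote its generator by $Q_N^{\rm BC}$.

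Let $\mathfrak P_\la(u)$ be $\det[\mathsf p_{l_i}(u_j)]/\Delta(u)$, normalised to equal one at $1^N$, where $\Delta$ is the Vandermonde determinant. By \cite{OO06}, the boundary kernels of type BC are given, in the coordinates \eqref{quad}, by
\begin{equation}\label{bcker}
F_u(\om)=\sum_\la\Lambda_N^{\rm BC}(\om,\la)\mathfrak P_\la(u),\qquad u\in[0,1]^N .
\end{equation}
Cuenca's semigroup is the unique one intertwined with the level $N$ chains by these kernels.

\begin{proof}[Proof of Theorem \ref{t:bc}]
Let $w'=\sbb$. The Jacobi operator $\mathcal J=u(u-1)\partial^2+((c+1)u-\sbb-1)\partial$ has eigenvalue $n(n+c)$ on $\mathsf p_n$. By \eqref{D1}, $D_1=(u-1)\{\mathcal J-(z+z'+c)u\partial+zz'\}$. The classical recurrence and structure relations are
\begin{align*}
(u-1)\mathsf p_n&=A_n(\mathsf p_{n+1}-\mathsf p_n)+C_n(\mathsf p_{n-1}-\mathsf p_n),\\
u(u-1)\mathsf p_n'&=nA_n(\mathsf p_{n+1}-\mathsf p_n)-(n+c)C_n(\mathsf p_{n-1}-\mathsf p_n).
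\end{align*}
They show that $D_1$ acts on the $\mathsf p_n$ as the birth-and-death generator \eqref{bd} with $N=1$.

For general $N$, the operator $\Delta D_N\Delta^{-1}$ differs by a constant from the sum of $N$ copies of $D_1$ with parameters $z_N,z_N'$. Indeed, Lemma \ref{l:D} verifies this on the alternants $\det[u_j^{l_i}]$, which span the antisymmetric polynomials. The value of $\det[\mathsf p_{l_i}(u_j)]/\Delta$ at $1^N$ is proportional to the function used in the Doob transform \cite[Lemma 6.1]{BK}. Hence
\[
D_N\mathfrak P_\la=\sum_\mu Q_N^{\rm BC}(\la,\mu)\mathfrak P_\mu ,
\]
where the diagonal entry is fixed by $D_N\mathfrak P_\la(1^N)=0$.

The function $F_u$ is analytic near $[0,1]^N$, so \eqref{bcker} can be differentiated term by term. Let $\om_t$ be the one-sided boundary process, and take Jacobi coefficients in \eqref{mp}. We find that $\E\Lambda_N^{\rm BC}(\om_t,\cdot)$ solves the forward equation for $Q_N^{\rm BC}$. By uniqueness for that equation, $T_t$ satisfies the relations which characterise Cuenca's semigroup.
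\end{proof}

\subsection{The scaling limit}
For $\varpi=(\boldsymbol a,\delta)\in\Omega^{\rm P}$ and $0<s_1<\dots<s_n$, put
\[
\Upsilon_s(\varpi)=\prod_{i=1}^n\Big\{e^{-s_i(\delta-\sum_ja_j)}\prod_j(1+s_ia_j)^{-1}\Big\}.
\]
These functions vanish at infinity. By the Stone--Weierstrass theorem, they span a dense subspace of $C_\infty(\Omega^{\rm P})$. Let $S_t$ be the diffusion with generator
\[
\mathcal L=\sum_i(s_i^2\partial_i^2-\mathfrak s\,s_i\partial_i)+2\sum_{i\ne j}\frac{s_is_j}{s_i-s_j}\partial_i .
\]
In logarithmic coordinates it is the Doob transform of drifted Brownian motions by $\prod_{i<j}\sinh((r_j-r_i)/2)$. It neither collides nor explodes. Define
\[
U_t(s;\varpi)=\E_s\Big[\Upsilon_{S_t}(\varpi)\exp\Big(-\int_0^t\sum_iS^i_r\,dr\Big)\Big].
\]

\begin{lemma}\label{l:dual}
Consider one-sided processes for which \eqref{mp} is a martingale when the $u_i\in(0,1)$ are distinct. Suppose that $\Sigma=\mathfrak s$, $\kappa=zz'\to\infty$ and $(z+z')/\kappa\to0$. Then, uniformly in the starting point,
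\[
\E\,\Upsilon_s(\iota_\kappa\om_t)-U_t(s;\iota_\kappa\om_0)\longrightarrow0 .
\]
\end{lemma}
\begin{proof}
Put $u_i=1-s_i/\kappa$. The inequalities $1-y^2\le(1-y)e^y\le1$ on $[0,1]$ give $|F_u(\om)-\Upsilon_s(\iota_\kappa\om)|\le\sum s_i/\kappa$. The function $U^\kappa(t,s)=\E F_u(\om_t)$ satisfies $\partial_tU^\kappa=D_nU^\kappa$. By \eqref{D1}, the coefficients of $D_n$ in the variables $s$ converge locally uniformly to those of $\mathcal L-\sum s_i$.

Since $|\Phi|\le1$ in the unit disc, Cauchy's estimate gives $|(1-u)^j\Phi^{(j)}(u)|\le j!$ on $[0,1)$. So the $s$-derivatives of $U^\kappa$ are locally bounded, uniformly in $\kappa$, $t$ and $\om_0$. Apply It\^o's formula to $U^\kappa(t-r,S_r)\exp(-\int_0^r\sum_iS^i)$ until $S$ leaves a compact subset of the chamber. Let $\kappa\to\infty$, and then enlarge the compact set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:pick}]
The $N$-particle Pickrell diffusion of \cite{BK}, with $\alpha=0$, is
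\[
dx_k=\sqrt{2a(x_k)}\,dB_k+\Big(-\mathfrak sx_k+N+\sum_{l\ne k}H(x_k,x_l)\Big)dt .
\]
This is \eqref{sde1} for $N$ particles of charge one, with $z=z'=-N$ and $w'=\mathfrak s+2N$. Since $p(-N)=0$, identity \eqref{tail} shows that \eqref{sde2} holds too. By \eqref{Af} and It\^o's formula, \eqref{mp} is a local martingale. It is a martingale by the Cauchy estimate above. So Lemma \ref{l:dual} applies, with $\kappa=N^2$.

Start these diffusions from the coherent system associated with $\varpi$. By \cite[Lemma 5.2]{BK}, their images under $\iota_{N^2}$ converge at each fixed time to the boundary Pickrell process started at $\varpi$. Its semigroup $T_t^{\rm P}$ therefore satisfies $T_t^{\rm P}\Upsilon_s=U_t(s;\cdot)$.

By Theorem \ref{t:bc} and Lemma \ref{l:mp}, Lemma \ref{l:dual} also applies to Cuenca's processes. Hence, for every $f\in C_\infty(\Omega^{\rm P})$ and $t\ge0$,
\[
\sup_\om\big|T_t(f\circ\iota_\kappa)(\om)-T_t^{\rm P}f(\iota_\kappa\om)\big|\longrightarrow0 .
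\]
Convergence in the Skorokhod space follows from \cite[Chapter 4, Theorem 2.11]{EK86}. The approximating paths are continuous, so the convergence holds in $C([0,\infty),\Omega^{\rm P})$.
\end{proof}

\end{document}
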